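# Completing dense quadrilateral-free graphs, and a disproof of the Erdős–Simonovits 4-cycle conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nearly extremal $C_4$-free bipartite graph with about $q^2+q+1$ vertices on each side can, after deleting a few vertices, be completed to a $(q+1)$-regular $C_4$-free graph. We deduce that $\mathrm{ex}(q^2+q+2,C_4)=\frac12q(q+1)^2+2$ for all large $q=2^k$ and for many other prime powers. This disproves the Erdős–Simonovits conjecture that, for large $n$, every $n$-vertex graph with $\mathrm{ex}(n,C_4)+1$ edges has at least two 4-cycles. We also obtain new exact Zarankiewicz numbers and improve the upper bounds on the multicolour Ramsey numbers of $C_4$ by an unbounded amount.

## 1. Introduction

Let $\mathrm{ex}(n,C_4)$ and $z(n)$ be the largest sizes of $C_4$-free subgraphs of $K_n$ and $K_{n,n}$. Let $r_k(C_4)$ and $b_k(2)$ be the corresponding $k$-colour Ramsey numbers. Throughout,
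$$N=q^2+q+1.$$

We call the two sides of a bipartite graph *points* and *lines*. A *polarity* is an automorphism $\sigma$ of order two exchanging the sides. A point $x$ is *absolute* if $x\in\sigma x$. The *polarity graph* has the points as vertices, with $x\ne y$ adjacent when $x\in\sigma y$.

### Previous results

The literature is cited from memory.

* For prime powers $q$, Reiman [11] proved $z(N)=(q+1)N$. Dybizbański, Dzido and Radziszowski [5] determined $z(N-h)$ for $h\le3$ and conjectured the value for $h=4$. Damásdi, Héger and Szőnyi [4] independently found these and further exact values.
* Füredi [8] proved $\mathrm{ex}(N,C_4)=\frac12q(q+1)^2$ for prime powers $q>13$. Firke, Kosek, Nash and Williford [7] determined $\mathrm{ex}(N-1,C_4)$ for powers of 2. Ma and Yang [10] gave upper bounds near $N$, which leave a gap of order $q$ at $N+1$.
* He, Ma and Yang [9] proved stability for even $q$, for graphs with exactly $N$ vertices and within $q/2-o(q)$ edges of Füredi's bound.
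* Erdős and Simonovits [6] conjectured that $\mathrm{ex}(n,C_4)+1$ edges force at least two 4-cycles for large $n$, and in fact force $\Omega(\sqrt n)$ of them. He, Ma and Yang confirmed this for $n=N$ with $q$ a large power of 2. As I recall, they also proposed the value in Theorem 1 for $q=2^k$ and noted that it would give counterexamples.
* Irving, and Chung and Graham [3], proved $r_k(C_4)\le k^2+k+1$. The bound $b_k(2)\le k^2+k-2$ for $k\ge5$ is in [5]. I know of no improvement to either beyond an additive constant.

### New results

**Theorem 1.** Let $q$ be a sufficiently large prime power that either is a power of 2 or differs from every square by at least 3. Then
$$\mathrm{ex}(N+1,C_4)=\tfrac12q(q+1)^2+2,$$
and some graph with $N+1$ vertices and $\mathrm{ex}(N+1,C_4)+1$ edges has exactly one 4-cycle. Thus both forms of the Erdős–Simonovits conjecture are false.

**Theorem 2.** Let $q$ be a sufficiently large prime power and let $0\le h\le q^{1/50}$.

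(a) Every extremal graph for $z(N-h)$ arises from a projective plane of order $q$ by deleting $h$ points and $h$ lines. Hence
$$z(N-h)=(q+1)(N-2h)+I_q(h),$$
where $I_q(h)$ is the largest number of incidences between $h$ points and $h$ lines in such a plane.

(b) If $q-1$ is not a square, every extremal graph for $\mathrm{ex}(N-h,C_4)$ is an induced subgraph of a polarity graph of a plane of order $q$. In particular, $\mathrm{ex}(q^2+q,C_4)=\frac12q(q+1)^2-q$.

(c) If $q-1$ is not a square, then $z(N+1)=(q+1)N+3$.

Since $I_q(4)=z(4)=9$, part (a) gives Conjecture 5 of [5] for large $q$.

**Theorem 3.** For every sufficiently large integer $k$, both $r_k(C_4)$ and $b_k(2)$ are at most $k^2+k+1-\lfloor k^{1/50}\rfloor$.

All three follow from a structure theorem that needs no arithmetic assumption on $q$. Put
$$\tau=q^{1/50},\qquad t=\tau^9,$$
so that $t^5=o(q)$.

**Theorem 4 (completion).** Let $q$ be a sufficiently large integer. Let $G$ be a $C_4$-free bipartite graph with $n$ vertices on each side, where
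$$|n-N|\le\tau,\qquad e(G)\ge(q+1)(n-2\tau).$$
Then there is a set $X$ of $O(t)$ vertices such that $G-X$ is a subgraph of a $(q+1)$-regular $C_4$-free bipartite graph $G^*$. Each side of $G^*$ has $N+d$ vertices, with $0\le d=O(t)$, and $G^*$ has $O(tq)$ edges outside $G-X$. Every polarity of $G$ preserves $X$ and extends from $G-X$ to a polarity of $G^*$.

When $d=0$, the graph $G^*$ is a projective plane of order $q$.

Besides basic facts about cyclotomic integers, we use three classical results.

* A $C_4$-free graph on $n$ vertices has $O(n^{3/2})$ edges.
* For each prime power $q$, the plane $PG(2,q)$ has a polarity with exactly $q+1$ absolute points. Its polarity graph is $C_4$-free and has $\frac12q(q+1)^2$ edges (Erdős–Rényi–Sós, Brown).
* **Baer's theorem** [1]: every polarity of a projective plane of order $q$ has at least $q+1$ absolute points.

## 2. Detecting missing incidences

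Asymptotic notation refers to $q\to\infty$ and is uniform over graphs and vertices. Every statement about points has a dual statement about lines. We identify a line with its set of points.

In a $C_4$-free bipartite graph, define
$$f(x)=q+1-\deg x,\qquad g(x)=\sum_{y\sim x}f(y),\qquad F=\sum_x|f(x)|.$$
Call $x$ *full* if $f(x)=0$ and *deficient* if $f(x)>0$. Let $M(x)$ be the set of other vertices on the side of $x$ that have no common neighbour with $x$, and put $m(x)=|M(x)|$. If that side has $N+\rho$ vertices, counting paths of length two gives
$$m(x)=qf(x)+g(x)+\rho. \tag{1}$$
We will always have $\rho=O(t)$.

For $p\notin L$, let $c(p,L)$ be the number of paths of length three from $p$ to $L$. These paths are internally disjoint, so
$$|L\cap M(p)|=\deg L-c(p,L)\ \ge\ f(p)-f(L). \tag{2}$$

Let $U$ be a set of full vertices of a $C_4$-free bipartite graph $H$, and let $D$ be its complement. Call $(H,U)$ *tame* if:

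* each side has $N+O(t)$ vertices, all degrees are at most $q+1$, and $F=O(tq)$;
* every vertex has $q-o(q)$ neighbours in $U$;
* $m(x)=o(q)$ for every $x\in U$.

Unless stated otherwise, $U$ is the set of all full vertices.

A *gap* is a nonincident pair $(p,L)$ with $c(p,L)\le q/2$. Let $Q(p)$ be the set of lines forming a gap with $p$. Let $R(p)$ be the set of points of $M(p)\cap U$ that lie on no line of $Q(p)$.

**Lemma 5.** Suppose $(H,U)$ is tame.

(i) The ends of a gap lie in $D$. So do the interior vertices of every path of length three joining them.

(ii) For a suitable constant $C$ and every $p$, the number $b=f(p)-|Q(p)|+Ct$ is nonnegative and $|R(p)|\le b^2$.

*Proof.* We use the following observation.

$(*)$ *If $p\in\ell$, then the lines of $M(\ell)$ cover $M(p)\cap U$.*

Indeed, a point $x\in M(p)\cap U$ lies on $q+1$ lines, none through $p$, while $\ell$ has at most $q$ points other than $p$.

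(i) If $(p,L)$ is a gap, then by (2) the line $L$ has at least $q/2-o(q)$ points in $M(p)\cap U$. Thus $p\in D$, and dually $L\in D$. If $p,\ell,y,L$ is a path, then $L\notin M(\ell)$, so each line of $M(\ell)$ covers at most one of those points. By $(*)$, $m(\ell)\ge q/2-o(q)$. Hence $\ell\in D$, and dually $y\in D$.

(ii) We have $\sum_{\ell\ni p}(g(\ell)-f(p))\le F$, and all terms are nonnegative. Call a line $\ell\ni p$ *good* if $\ell\in U$ and $m(\ell)\le f(p)+Ct$. By (1), for suitable $C$, at most $q/4+o(q)$ lines through $p$ are not good.

For good $\ell$, part (i) gives $Q(p)\subseteq M(\ell)$. So $M(\ell)\setminus Q(p)$ consists of at most $b$ lines, and by $(*)$ they cover $R(p)$.

Let $L$ be one of these lines. Since $c(p,L)>q/2$, it meets some good line $\ell'$. Thus $L$ is not in the cover belonging to $\ell'$, and so $|L\cap R(p)|\le b$. Therefore $|R(p)|\le b^2$. ∎

## 3. Proof of the completion theorem

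### Step 1. Almost all vertices are full

Write $e=e(G)$ and $a=e/n$. Counting collinear pairs gives
$$\sum_L(\deg L-a)^2\le n\bigl(n-1-a(a-1)\bigr).$$
Together with its dual and the hypotheses, this yields $a=q+1+O(\tau/q)$ and $\sum_x f(x)^2=O(\tau q^2)$.

The number of walks of length three from points to lines is
$$\sum_{p\in L}\deg p\,\deg L\ \ge\ e\exp\Bigl(\frac1e\sum_x\deg x\log\deg x\Bigr)\ \ge\ ea^2,$$
by AM–GM and convexity.

A nonincident pair is joined by at most $\min(\deg p,\deg L)$ such walks. An incident pair is joined by $\deg p+\deg L-1$ of them, which exceeds that minimum by at most $q+|f(p)|+|f(L)|$. Therefore
$$ea^2\le ne-\frac12\sum_{p,L}|f(p)-f(L)|+qe+\sum_x|f(x)|\deg x.$$
The last sum is at most $(q+2)\sum_x f(x)^2=O(\tau q^3)$, and $n+q-a^2=O(\tau)$. Hence some line $L$ satisfies $\sum_p|f(p)-f(L)|=O(\tau q)$.

Since $\sum_pf(p)=O(\tau q)$, the integer $f(L)$ must be zero. With the dual argument, we obtain
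$$\sum_x|f(x)|=O(\tau q). \tag{3}$$

### Step 2. Deleting exceptional vertices

Let $u(x)=|f(x)|$, computed in $G$. Put
$$X_1=\{x:u(x)>q\tau^{-8}\},\qquad X_2=\Bigl\{x:\sum_{y\sim x,\ y\notin X_1}u(y)>q\tau^{-3}\Bigr\}.$$
By (3), $|X_1|=O(t)$. If $X_2$ contained $j=\lfloor\tau^5\rfloor$ vertices, inclusion–exclusion would give
$$jq\tau^{-3}\le O(\tau q)+\binom j2q\tau^{-8},$$
which is false. So $X=X_1\cup X_2$ has size $O(t)$.

Let $G_0=G-X$, and use the subscript 0 for its parameters. Each deleted vertex has at most one common neighbour with any other vertex. Thus
$$F_0=O(tq),\qquad |f_0(x)|=O(q\tau^{-8}),\qquad \sum_{y\sim x}|f_0(y)|=O(q\tau^{-3}). \tag{4}$$

*All degrees in $G_0$ are at most $q+1$.* Suppose $f_0(L)<0$. By (2), each full point off $L$ belongs to $M(x)$ for some $x\in L$. So $\sum_{x\in L}m(x)\ge q^2-O(tq)$. But $\sum_{x\in L}g_0(x)\le F_0$, because $f_0(L)<0$. Hence (1) and (4) give
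$$\sum_{x\in L}m(x)\le qg_0(L)+O(tq)=o(q^2),$$
a contradiction. It now follows from (1) and (4) that $G_0$ is tame.

Let $Z=\{x:f_0(x)>\tau^2\}$. We claim that
$$|Z|=o(q),\qquad \sum_x f_0(x)^{3/2}=o(q^{3/2}),\qquad \sum_{f_0(x)>0}\sqrt{g_0(x)}=o(q^{3/2}). \tag{5}$$

A vertex of $Z$ either has $u(x)>\tau^2-1$ or has two neighbours in $X$. So $|Z|=O(q/\tau+t^2)$.

Next, $f_0(x)$ is at most $u(x)$ plus the number of neighbours of $x$ in $X$. So the first sum in (5) is $O(\tau q\cdot q^{1/2}\tau^{-4}+t^{3/2}q)$.

In the second sum, the vertices with $u(x)>0$ contribute $O(\tau q\cdot q^{1/2}\tau^{-3/2})$. Every other deficient vertex has a neighbour $z\in X$. For each $z\in X$, the sum of $g_0$ over its surviving neighbours is at most $F_0$. These vertices therefore contribute $O(t^2q)$. This proves (5).

### Step 3. Filling the gaps with an end outside $Z$

Add, one at a time, all gaps of $G_0$ that have an end outside $Z$. We show that the graph stays $C_4$-free with maximum degree at most $q+1$.

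Suppose this holds for the current graph $H$. A vertex outside $Z$ has gained at most $\tau^2$ neighbours. A vertex in $Z$ has gained $O(q\tau^{-8})$ neighbours, all outside $Z$. So $g=O(q\tau^{-3})$ still holds. Hence $H$ is tame, and every vertex has $q-O(q\tau^{-3})$ full neighbours.

Let $(p,L)$ be the next pair, say with $p\notin Z$. Every new path of length three from $p$ to $L$ has an interior vertex that was deficient in $G_0$. There are only $o(q)$ such paths. Thus, in $H$,
$$|L\cap M(p)|\ge q/2-o(q).$$
In particular $p$ is still deficient, and dually so is $L$.

Suppose some $x\in L$ is collinear with $p$. By (2), every full line through $x$ and not through $p$ has at least $f(p)$ points in $M(p)$. Since $f(p)\le\tau^2$,
$$m(p)\ge f(p)\bigl(q-O(q\tau^{-3})\bigr)+q/2-o(q)=qf(p)+q/2-o(q).$$
This contradicts (1). So $c(p,L)=0$, and the edge can be added.

Call the resulting tame graph $G_1$. Every gap of $G_1$ has both ends in $Z$. Lemma 5(ii) therefore gives, in $G_1$,
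$$|M(p)\cap U|=O(t^2)\qquad(p\notin Z). \tag{6}$$
Each vertex $y$ has gained at most $f_0(y)$ neighbours, and has raised $\sqrt g$ at each of them by at most $\sqrt{f_0(y)}$. So (5) gives, again in $G_1$,
$$\sum_{x\in D}\sqrt{g(x)}=o(q^{3/2}). \tag{7}$$

### Step 4. Adding the missing vertices

We work in $G_1$. As in the classical embedding arguments of Bruck and Metsch, the new lines will be large sets of pairwise noncollinear points.

Let $\delta(y)$ be the number of deficient neighbours of $y$. Suppose $x,y$ are distinct collinear points. At least $q-f(y)-\delta(y)$ full lines pass through $y$ and not through $x$. Each contains at least $f(x)$ points of $M(x)\setminus M(y)$. By (1),
$$|M(x)\cap M(y)|\le g(x)+O(t)+f(x)\bigl(f(y)+\delta(y)\bigr). \tag{8}$$

Sum (8) over the collinear pairs in $D$, ordering each pair so that $g(x)\le\sqrt{g(x)g(y)}$. We have $|D|\le F=O(tq)$ and $\sum_{y\in D}\delta(y)=O(|D|^{3/2})$. By (7), the total is at most
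$$\Bigl(\sum_{x\in D}\sqrt{g(x)}\Bigr)^2+O(t^3q^2)+O\bigl((tq)^{5/2}\bigr)=o(q^3).$$
Fix $\eta=\eta(q)\to0$ such that this total and its dual are at most $\eta^2q^3$.

Call a point $p\in D\setminus Z$ *typical* if $M(p)\cap D$ contains at most $\eta q^2$ collinear pairs. By double counting, all but $o(q)$ deficient points are typical.

A typical point $p$ has $f(p)=1$. Otherwise, by (2) and (6), there would be $q^2-O(t^2q)$ lines each containing two points of $M(p)\cap D$.

So a typical $p$ has $m(p)=q+o(q)$. All but $o(q)$ points $x\in M(p)$ are typical and collinear with only $o(q)$ points of $M(p)$. These points satisfy
$$|M(x)\mathbin\triangle M(p)|=o(q). \tag{9}$$

For typical points, write $p\approx p'$ if $|M(p)\cap M(p')|\ge q/2$. In that case some $x$ satisfies (9) for both $p$ and $p'$, so $|M(p)\mathbin\triangle M(p')|=o(q)$. Thus $\approx$ is an equivalence relation.

By (9), each class has at least $q-o(q)$ points. By (8), its points are pairwise noncollinear. Each has degree $q$, and there are fewer than $q(q+2)$ lines, so a class has at most $q+1$ points.

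Add each of the $O(t)$ classes as a new line. Dually, add a new point for each class of lines. Since the classes are disjoint, the resulting graph $G_2$ is $C_4$-free with maximum degree at most $q+1$.

All typical vertices are now full, so $G_2$ has only $o(q)$ deficient vertices. Every vertex has $f=o(q)$. New vertices have $g=0$, and at old vertices $g$ has increased by at most $o(q)$. Hence $G_2$ is tame.

### Step 5. Filling the remaining gaps

**Claim.** If $(H,U)$ is tame and $|D|=o(q)$, then $|Q(p)|=f(p)$ for every vertex $p$, and $c(p,L)=0$ for every gap.

*Proof.* Suppose $s=f(p)-|Q(p)|\ge1$. Since $f(p)=o(q)$, formula (1) gives
$$|R(p)|\ge m(p)-|D|-(q+1)|Q(p)|\ge sq-o(q).$$
But Lemma 5 gives $|R(p)|\le(s+Ct)^2=o(sq)$. So $|Q(p)|\ge f(p)$, and Lemma 5 now yields
$$|R(p)|=O(t^2)\quad\text{for every vertex }p. \tag{10}$$

For the reverse inequality we may assume $p\in D$. Let $\mathcal B$ consist of the lines through $p$ together with $Q(p)$. Since $Q(p)\subseteq D$, we have $|\mathcal B|=O(q)$.

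No point $x\in U$ lies on two lines of $\mathcal B$. By Lemma 5(i), both lines would have to be in $Q(p)$, and every line $\ell\in U$ through $p$ would miss both. By (2), each such $\ell$ would contain two points of $M(x)$, at least one different from $p$. This would give $m(x)\ge q-o(q)$, contrary to tameness.

There are $(1-o(1))q^2$ lines of $U$ with no point in $D$. If one of them misses $\ell\in\mathcal B$, it belongs to $R(\ell)$, since $Q(\ell)\subseteq D$. By (10), this excludes only $O(t^2q)$ of them. So some such line meets every member of $\mathcal B$, necessarily in distinct points. Hence $|\mathcal B|\le q+1$, which says $|Q(p)|\le f(p)$.

Finally, suppose $L\in Q(p)$ and some $x\in L$ is collinear with $p$. Choose a line $L'\in U$ through $x$ that avoids $(D\cup R(p))\setminus\{x\}$. By (2), it has at least $f(p)$ points in $M(p)$. Each lies on a line of $Q(p)\setminus\{L\}$. There are only $f(p)-1$ such lines, and each meets $L'$ at most once. This is a contradiction. ∎

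Fix $U$ to be the set of full vertices of $G_2$. By the Claim, adding a gap preserves $C_4$-freeness and tameness, and a gap exists as long as some vertex is deficient. So we reach a $(q+1)$-regular $C_4$-free graph $G^*$. Its sides have a common size $N+d$ with $d=O(t)$, and $d\ge0$ by (1). By (4), it has $O(tq)$ edges outside $G_0$.

Each edge added in this step was a gap of $G_2$, and each $p$ gained exactly $|Q(p)|$ edges. So $G^*$ is $G_2$ with all its gaps added. Every step is therefore invariant under the automorphisms of $G$, including those exchanging the sides. A polarity extends to the new vertices through its action on the classes. This proves Theorem 4. ∎

## 4. Restoring the deleted vertices

We apply Theorem 4 in two settings.

In the *bipartite case*, $G$ is given, and we put $\lambda=0$.

In the *graph case*, $G$ is the bipartite double cover of a $C_4$-free graph $\Gamma$. Then $G$ is $C_4$-free, $e(G)=2e(\Gamma)$, and $G$ has a polarity $\sigma$ with no absolute point. Extend $\sigma$ to $G^*$. Call the edges $\{x,\sigma x\}$ of $G^*$ *loops*, and let $\lambda$ be their number. The polarity graph $\Gamma^*$ of $G^*$ has minimum degree at least $q$, and
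$$2e(\Gamma^*)=(q+1)(N+d)-\lambda.$$

Define a side-preserving map $\pi:V(G)\to V(G^*)$ as follows. It is the identity outside $X$. It sends $v\in X$ to a vertex adjacent in $G^*$ to as many as possible of the neighbours of $v$ outside $X$. In the graph case, choose $\pi$ to commute with $\sigma$.

Put $\kappa=|V(G)|-|\pi(V(G))|$. In the graph case $\kappa$ is even. Let $\mu$ count the non-loop edges of $G^*$ that have both ends in the image of $\pi$ but are not images of edges of $G$.

**Lemma 6.**
$$e(G)=(q+1)(2n-N-d-\kappa)-\lambda-\mu+o(q). \tag{11}$$

*Proof.* Let $\Phi=\Theta(tq)$ bound the number of edges of $G^*$ outside $G-X$. Take a line $v\in X$, and let $B$ be its set of points outside $X$. Put $b=|B|$ and $j=|B\cap\pi(v)|$.

No line of $G-X$ contains two points of $B$. So, summing over the lines of $G^*$,
$$\sum_L\max(|L\cap B|-1,0)\le\Phi.$$
In $G^*$, each point is collinear with all but $d$ others. Counting the joins from $B\setminus\pi(v)$ to $B\cap\pi(v)$, and then all collinear pairs of $B$, gives
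$$(b-j)(j-d)\le\Phi,\qquad b(b-1-d)\le j\Phi.$$
Use the first inequality if $j\ge\Phi^{1/3}$ and the second otherwise. Either way $b-j=O(\Phi^{2/3})$. Summed over $X$, this is $O(t(tq)^{2/3})=o(q)$.

Let $X'=X\cup(\pi(X)\cap V(G-X))$. Discard the $o(q)$ edges just counted. Also discard the $O(t^2)$ edges inside $X'$, and the $O(t^2)$ edges joining $X'$ to vertices with at least two neighbours in $X'$. The remaining edges map injectively to non-loop edges of $G^*$.

The number of vertices of $G^*$ outside the image is $w=2(N+d-n)+\kappa=O(t)$. They meet $(q+1)w-O(t^2)$ edges, of which $O(t)$ are loops. Hence
$$e(G)=(q+1)(N+d-w)-\lambda-\mu+o(q),$$
which is (11). ∎

**Lemma 7.** Suppose $\mu=o(q)$, and on each side $\pi$ is injective apart from at most one pair with a common image. Then one can delete one vertex from each such pair so that $\pi$ embeds the rest of $G$ in $G^*$. In the graph case, the deleted set can be chosen $\sigma$-invariant.

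*Proof.* Call the images of these pairs *double*. Let $p\notin L$ be a point and a line in the image of $\pi$, with $L\ne\sigma p$ in the graph case. In $G^*$ they are joined by at least $q+1-d$ internally disjoint paths of length three.

At most three of these paths contain a loop, because a middle loop must use the common point of $L$ and $\sigma p$. So all but $o(q)$ of the paths are *intact*: their interior vertices have unique preimages, and their edges are images of edges of $G$.

From each pair, keep a vertex whose edges account for at least $q/5$ edges at the double vertex. In the graph case, do this symmetrically, so that the two kept vertices are nonadjacent. In the bipartite case, if there are two nonadjacent double vertices, choose the kept vertices so that at least $q/5$ intact paths lift to paths between them. One of the four possible choices achieves this.

If a remaining edge were mapped to a non-edge, some intact path would lift to a path joining its ends. This would give a 4-cycle in $G$. ∎

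The next lemma bounds the gain from extra vertices.

**Lemma 8.** Let $P$ be a graph and $E_0\subseteq E(P)$. Let $S$ be a set of vertices, no two of which have a common neighbour in $P-E_0$.

(a) If $P$ has diameter at most two, then $|S|\le|E_0|+2$.

(b) If $P$ is the incidence graph of a projective plane, then $|S|\le|E_0|+3$. If moreover $S$ is independent in $P-E_0$, then $|S|\le|E_0|+2$.

*Proof.* Call a component of $(V(P),E_0)$ a *block* if it lies inside $S$. If there are $c$ blocks, then $|S|\le|E_0|+c$. The edges of $P$ between distinct blocks form a matching.

Suppose $x\in T$ and $x'\in T'$ lie in distinct blocks and are at distance at most two in $P$. A shortest path between them has exactly one edge outside $E_0$. So $x$ is matched into $T'$, or $x'$ is matched into $T$.

(a) Of any two blocks, one is therefore entirely matched into the other. That block has no edge to a third block, so no third block exists.

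(b) Of any two blocks containing points, one has all its points matched to lines of the other. A block can play the first role only once. So at most three blocks contain points, and if three do, each of them also contains a line. Also, at most one block has no line. The dual statements hold too.

If $c\ge4$, then exactly three blocks contain points, so every block contains a line. This contradicts the dual bound, and thus $c\le3$.

If $S$ is independent in $P-E_0$, the matching is empty. Then at most one block contains points and at most one contains lines, so $c\le2$. ∎

## 5. Arithmetic restrictions on the completion

The incidence matrix $A$ of $G^*$ satisfies
$$AA^{T}=qI+J-M,$$
where $J$ is the all-ones matrix and $M$ is the adjacency matrix of a $d$-regular simple graph. The next lemma is the determinant argument of Bose and Connor [2].

**Lemma 9.** If $q>8$ is a prime power and $q-1$ is not a square, then $d\ne1$.

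*Proof.* If $d=1$, then $M$ is a perfect matching with, say, $s$ edges. Thus
$$(\det A)^2=(q+1)^2(q-1)^{s-1}(q+1)^s.$$
So $q-1$ or $q+1$ is a square. The only prime powers of the form $(x-1)(x+1)$ are 3 and 8. ∎

**Lemma 10.** Let $q$ be as in Theorem 1. In the graph case, $d=2$ implies $\lambda\ge q-1$.

*Proof.* Use the polarity to make $A$ symmetric, so that $\lambda=\operatorname{tr}A$. The graph $M$ is a union of cycles. Hence each eigenvalue $\theta$ of $A$ on $\mathbf 1^\perp$ satisfies
$$\theta^2=q+\xi+\xi^{-1}$$
for some root of unity $\xi$.

We claim that $\theta\in\mathbb Q(\theta^2)$ implies $\theta\in\mathbb Z$. Under this assumption $\theta\in\mathbb Z[\xi]$, and it suffices to show that $\xi+\xi^{-1}$ is rational.

Suppose first that 4 divides the order of $\xi$. Then $\mathbb Z[\xi]=\mathbb Z[\xi^2]\oplus\xi\mathbb Z[\xi^2]$. Writing $\theta=\alpha+\beta\xi$ accordingly gives $\xi+\xi^{-1}=2\alpha\beta\xi$. So $(\xi+\xi^{-1})/2$ is an algebraic integer whose conjugates all have modulus less than 1. It is therefore zero.

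Otherwise $\xi=\pm\omega^2$, where $\omega$ has odd order. With $\nu=\omega+\omega^{-1}$, we have $\theta^2=q\pm(\nu^2-2)$. Since 2 is unramified in $\mathbb Z[\omega]$, it follows that $\theta\equiv q+\nu\pmod2$, and so $\theta^2\equiv(q+\nu)^2\pmod4$. According to the sign, this gives
$$q\nu+\binom q2+1\equiv0\quad\text{or}\quad \nu^2+q\nu+\binom q2-1\equiv0\pmod2.$$
Because $q$ is odd or divisible by 4, both polynomials in $\nu$ are nonzero over $\mathbb F_2$.

Modulo a prime above 2, we thus have $\nu^4=\nu$, that is, $(\omega^3-1)(\omega^5-1)=0$. Reduction is injective on roots of unity of odd order, so $\omega$ has order 1, 3 or 5. For order 5, taking norms from $\mathbb Q(\sqrt5)$ would make $q^2\pm q-1$ a square, which is false for $q>2$. This proves the claim.

Consequently every noninteger eigenvalue $\theta$ is conjugate to $-\theta$, and the two have equal multiplicity.

If $q$ differs from every square by at least 3, there is no integer eigenvalue on $\mathbf1^\perp$. Then $\lambda=q+1$.

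If $q\ge16$ is a power of 2, none of $q\pm1$, $q\pm2$ is a square. So every integer eigenvalue on $\mathbf1^\perp$ has $\theta^2=q$, and
$$\operatorname{tr}(AM)=2(q+1)+\sum_\theta\theta(q-\theta^2)=2(q+1).$$
View $A$ as a graph with loops. Suppose the neighbourhood of $x$ contains no looped vertex. It has odd size $q+1$ and induces a graph of maximum degree at most one, so it has an isolated vertex. This means $(AM)_{xx}\ge1$. Therefore
$$N+2\le\lambda(q+1)+2(q+1),$$
which gives $\lambda\ge q-1$. ∎

## 6. Proofs of Theorems 1–3

### Proof of Theorem 1

*Construction.* Take a polarity graph of $PG(2,q)$ with $\frac12q(q+1)^2$ edges. Let $a$ be an absolute point, and let $b,b'$ be two of its neighbours. The lines $\sigma a$ and $\sigma b$ meet in $a$ itself, so $a$ and $b$ have no common neighbour. The same holds for $a$ and $b'$.

Join a new vertex $v$ to $a$ and $b$. This gives a $C_4$-free graph with $\frac12q(q+1)^2+2$ edges. Adding $vb'$ creates exactly one 4-cycle, namely $v\,b\,a\,b'$.

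*Upper bound.* Suppose $\Gamma$ is $C_4$-free on $N+1$ vertices and
$$2e(\Gamma)\ge q(q+1)^2+6=(q+1)(N-1)+6.$$
Theorem 4 applies to its double cover, and (11) gives
$$(q+1)(d+\kappa)+\lambda+\mu\le3q+o(q).$$
Thus $d+\kappa\le3$. Recall that $\kappa$ is even. Lemma 9 excludes $d=1$, so three cases remain.

**Case $d=3$.** Here $\kappa=0$ and $\mu=o(q)$. By Lemma 7, $G$ lies in $G^*$ with two points and two lines deleted. So
$$2e(\Gamma)\le(q+1)(N+3)-4(q+1)+3=(q+1)(N-1)+3.$$

**Case $d=2$.** Here $\kappa=0$. Lemma 10 gives $\lambda\ge q-1$, so $\mu=o(q)$. By Lemma 7, $\Gamma$ lies in $\Gamma^*$ with one vertex deleted. So
$$2e(\Gamma)\le(q+1)(N+2)-(q-1)-2q=(q+1)(N-1)+4.$$

**Case $d=0$.** Since $n=N+1$, we have $\kappa=2$. Baer's theorem gives $\lambda\ge q+1$, so $\mu=o(q)$. By Lemma 7, there are a vertex $v$ and an edge set $E_0$ with $\Gamma-v\cong\Gamma^*-E_0$. The graph $\Gamma^*$ has diameter two, so Lemma 8(a) gives $\deg v\le|E_0|+2$. Hence
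$$2e(\Gamma)\le2e(\Gamma^*)+4\le(q+1)(N-1)+4.$$

Each case is a contradiction. ∎

### Proof of Theorem 2

(a) Deleting $h$ points and $h$ lines from a plane leaves $(q+1)(N-2h)+s$ edges, where $s$ counts the incidences among the deleted vertices. So an extremal graph has at least $(q+1)(N-2h)$ edges. Now (11) forces $d=\kappa=0$ and $\mu=o(q)$. By Lemma 7, the graph embeds in a plane of order $q$. By extremality, it is an induced subgraph.

(b) Deleting vertices from a polarity graph shows that an extremal $\Gamma$ has $2e(\Gamma)\ge(q+1)(N-2h-1)$. By (11),
$$(q+1)(d+\kappa)+\lambda+\mu\le q+o(q).$$
Lemma 9 gives $d=0$. Baer's theorem then gives $\kappa=0$ and $\mu=o(q)$. By Lemma 7 and extremality, $\Gamma$ is an induced subgraph of $\Gamma^*$.

For $h=1$, note that $\Gamma^*$ has at most $\frac12q(q+1)^2$ edges and minimum degree at least $q$. The standard polarity graph attains both bounds.

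(c) For the lower bound, join a nonincident point and line of a plane by a new path of length three.

Suppose $n=N+1$ and $e(G)\ge(q+1)N+4$. By (11),
$$(q+1)(d+\kappa)+\mu\le2q+o(q).$$
Lemma 9 excludes $d=1$. If $d=2$, then $\kappa=0$ and $\mu=o(q)$, so Lemma 7 gives $e(G)\le(q+1)N+1$.

If $d=0$, then $\pi$ identifies exactly one pair on each side, and $\mu=o(q)$. By Lemma 7, $G$ consists of $G^*-E_0$, for some edge set $E_0$, together with one extra point and one extra line. Apply Lemma 8(b) to the set $S$ of their neighbours in $G^*$. If the two extra vertices are adjacent, then $S$ is independent in $G^*-E_0$. Whether or not they are adjacent, $e(G)\le(q+1)N+3$, a contradiction. ∎

### Proof of Theorem 3

Put $q=k$, $h=\lfloor k^{1/50}\rfloor$ and $n=N-h$.

In a $k$-colouring of $K_{n,n}$, some colour class has at least
$$\frac{n^2}{k}=(k+1)(N-2h+1)+\frac{(h-1)^2}{k}$$
edges. If it were $C_4$-free, (11) would bound its size by $(k+1)(N-2h)+o(k)$, a contradiction.

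In a $k$-colouring of $K_n$, some colour class $\Gamma$ has
$$2e(\Gamma)\ge\frac{n(n-1)}k=(k+1)(N-2h)+\frac{h^2-h}{k}.$$
Suppose it is $C_4$-free. Its completion has either $d\ge1$ or, by Baer's theorem, $\lambda\ge k+1$. So (11) gives $2e(\Gamma)\le(k+1)(N-2h-1)+o(k)$, again a contradiction. ∎

The exponent $1/50$ has not been optimized. The results require large parameters, so they do not decide the conjecture $b_5(2)=28$ of [5].

## References

1. R. Baer, Polarities in finite projective planes, *Bull. Amer. Math. Soc.* 52 (1946).
2. R. C. Bose and W. S. Connor, Combinatorial properties of group divisible incomplete block designs, *Ann. Math. Statist.* 23 (1952).
3. F. R. K. Chung and R. L. Graham, On multicolor Ramsey numbers for complete bipartite graphs, *J. Combin. Theory B* 18 (1975); R. W. Irving, Generalised Ramsey numbers for small graphs, *Discrete Math.* 9 (1974).
4. G. Damásdi, T. Héger and T. Szőnyi, The Zarankiewicz problem, cages, and geometries, *Ann. Univ. Sci. Budapest. Sect. Math.* 56 (2013).
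5. J. Dybizbański, T. Dzido and S. Radziszowski, On some Zarankiewicz numbers and bipartite Ramsey numbers for quadrilateral, arXiv (2013).
6. P. Erdős and M. Simonovits, Cube-supersaturated graphs and related problems, in *Progress in Graph Theory* (1984).
7. F. Firke, P. Kosek, E. Nash and J. Williford, Extremal graphs without 4-cycles, *J. Combin. Theory B* 103 (2013).
8. Z. Füredi, On the number of edges of quadrilateral-free graphs, *J. Combin. Theory B* 68 (1996).
9. J. He, J. Ma and T. Yang, Some extremal results on 4-cycles, *J. Combin. Theory B* 149 (2021); Some exact results on 4-cycles: stability and supersaturation, *CSIAM Trans. Appl. Math.* 4 (2023).
10. J. Ma and T. Yang, Upper bounds on the extremal number of the 4-cycle, *Bull. London Math. Soc.* 55 (2023).
11. I. Reiman, Über ein Problem von K. Zarankiewicz, *Acta Math. Acad. Sci. Hungar.* 9 (1958).
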